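\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[capitalise, nameinlink]{cleveref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\Lg}{Lg}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Stable rank of $C(X)$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a compact metric space of dimension $d$, and let $A$ be a unital $C(X)$-algebra whose fibers have stable rank at most $s$ and no nonzero representations of dimension less than $m$. We prove that $A$ has stable rank at most $s+\lceil d/2m\rceil$, and that this bound is attained for all $s$, $m$ and $d$. In particular, tensoring any C*-algebra with $C([0,1]^2)$ raises its stable rank by at most one, which answers a question of Rieffel.
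\end{abstract}
\maketitle
\parindent 0pt
\parskip 6pt

The stable rank $\sr(A)$ of a C*-algebra was introduced by Rieffel \cite{rieffel1} as a noncommutative dimension that controls nonstable K-theory. It counts complex dimensions, in the sense that $\sr(C(X))=\lfloor \dim(X)/2\rfloor+1$. Accordingly, Rieffel asked \cite[Question 1.8]{rieffel1} whether one always has
\[
\sr(C([0,1]^2)\otimes A)\leq \sr(A)+1.
\]

He proved this inequality with the circle in place of the square. The best general estimate we know of is $\sr(C(X)\otimes A)\leq \sr(A)+\dim(X)$, due to Nagisa, Osaka and Phillips \cite{nop}, and Ng and Sudo \cite{ng_sudo} reduced the problem for continuous fields to the case of trivial fields over cubes. These results spend one unit of stable rank on each \emph{real} dimension. The same loss appears in the work of Corach and Larotonda \cite{corach} and of Rieffel \cite{rieffel2} on the homotopy groups of the unitary groups of $M_n(A)$, where each further degree requires one further row and column.

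Seth and Vaidyanathan \cite{seth} showed that $K$-stability passes from the fibers to a continuous $C(X)$-algebra over a finite dimensional space. They solve a homotopy problem near each point, and reconcile the local solutions along overlaps of smaller dimension by using the next homotopy group. We apply their idea to a different space, namely the set of solutions of Bass' stable range condition. What this requires of a fiber is that its solution sets be highly connected. We prove that they are, gaining two degrees of connectivity at each step, by a division algorithm for Laurent polynomials modelled on the one Rieffel used for crossed products \cite[Sections 7 and 8]{rieffel1}. The outcome is the following.

\begin{mainthm}\label{thm:main}
Let $X$ be a compact metric space of finite covering dimension $d$, and let $A$ be a unital $C(X)$-algebra. Suppose that each fiber of $A$ has stable rank at most $s$, and has no nonzero representation of dimension less than $m$. Then
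\[
\sr(A)\leq s+\left\lceil \frac{d}{2m}\right\rceil .
\]
\end{mainthm}

The bound is optimal for all $s,m,d$ (\cref{rem:sharp}). For $m=1$ the condition on representations is empty, and we obtain an answer to Rieffel's question for C*-algebras; we do not treat general Banach algebras. At the other extreme, the dimension of $X$ drops out altogether.

\begin{mainthm}\label{thm:consequences}
Let $A$ be a C*-algebra of finite stable rank $s$.
\begin{enumerate}
\item $\sr(C([0,1]^2)\otimes A)\leq s+1$.
\item Suppose that $A$ is unital and has no nonzero representation of dimension less than $m$. If $n\geq s$ and $j\leq 2m(n-s+1)-2$, then $\pi_j(U(M_n(A)))\to \pi_j(U(M_{n+1}(A)))$ is bijective.
\item Suppose that $A$ is unital and has no nonzero finite dimensional representation. Then $\sr(C(X)\otimes A)\leq s+1$ for every compact Hausdorff space $X$, and $M_s(A)$ is $K$-stable.
\end{enumerate}
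\end{mainthm}

For $j=0$, part (2) is Rieffel's theorem \cite{rieffel2}. Earlier proofs of $K$-stability treat particular classes \cite{rieffel2, thomsen}, or assume a regularity property such as $\mathcal{Z}$-stability \cite{jiang} or pureness \cite{evington}. Part (3) needs no such property. Some passage to matrices is unavoidable there, since a simple C*-algebra need not be $K_1$-surjective \cite{villadsen} or $K_1$-injective \cite{toms}.

\section{Preliminaries}

\subsection{Stable rank}

Let $A$ be a unital C*-algebra. A rectangular matrix $a$ over $A$ is left invertible if and only if $a^*a$ is invertible, and this is an open condition. We regard elements of $A^n$ as columns, and write $\Lg_n(A)$ for the set of left invertible ones. The stable rank $\sr(A)$ is the least $n$ for which $\Lg_n(A)$ is dense in $A^n$. For non-unital $A$, it is defined to be $\sr(A^+)$. We use the following facts. The first is from \cite{rieffel1} and \cite{herman}, and the others are from \cite{rieffel1}.

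\begin{theorem}\label{thm:facts}
\leavevmode
\begin{enumerate}
\item A unital C*-algebra $A$ has $\sr(A)\leq n$ if and only if it satisfies Bass' condition: whenever $w\in A^n$ and $h\in A$ together form an element of $\Lg_{n+1}(A)$, there is $t\in A^n$ with $w+th\in \Lg_n(A)$.
\item The condition $\sr\leq n$ passes to ideals, quotients and inductive limits.
\item $\sr(M_m(C([0,1]^p)))=\lceil \lfloor p/2\rfloor /m\rceil+1$.
\end{enumerate}
\end{theorem}

The next two lemmas are standard, and we include their short proofs.

\begin{lem}\label{lem:matrices}
If $A$ is unital, $\sr(A)\leq s$ and $k\geq 0$, then the left invertible matrices are dense in $M_{s+k,1+k}(A)$.
\end{lem}
\begin{proof}
The case $k=0$ is the definition. If $k\geq 1$, perturb the given matrix so that the first $s$ entries of its first column form an element of $\Lg_s(A)$. Row operations then give $G\in GL_{s+k}(A)$ that carries this column to $(0,\ldots,0,1)^T$. After multiplying by $G$, induction allows us to perturb the upper right $(s+k-1)\times k$ block to be left invertible. The whole matrix is then left invertible, and we multiply back by $G^{-1}$.
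\end{proof}

\begin{lem}\label{lem:product}
If $A$ is unital and $I$ is a set, then $\sr(\ell^\infty(I,A))\leq \sr(A)$.
\end{lem}
\begin{proof}
Let $s=\sr(A)$ be finite, $a\in A^s$ and $\epsilon>0$. Choose $u\in \Lg_s(A)$ within $\epsilon$ of $a$. Then $u'=u|u|^{-1}(|u|+\epsilon)$ is within $2\epsilon$ of $a$, and $|u'|\geq \epsilon$. Now do this in each coordinate.
\end{proof}

The absence of small representations enters through the following form of Glimm's lemma. It is a version of the weak divisibility studied by Robert and R{\o}rdam \cite{robert}.

\begin{lem}\label{lem:pieces}
Suppose that $A$ is unital and has no nonzero representation of dimension less than $m$. Then there are $c_1,\ldots,c_r\in A$ generating $A$ as a left ideal, positive contractions $e_1,\ldots,e_r\in A$, and rows $y_1,\ldots,y_r\in M_{1,m}(A)$, such that $e_ic_i=c_i$ and $y_i^*y_i=\diag(e_i,\ldots,e_i)$ for each $i$.
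\end{lem}
\begin{proof}
Let $\omega$ be a pure state with GNS triple $(\pi,H,\xi)$, and choose an $m$-dimensional subspace $H_0\subset H$ with an orthonormal basis that begins with $\xi$. By Kadison's transitivity theorem, the subalgebra of all $a\in A$ such that $H_0$ reduces $\pi(a)$ maps onto $B(H_0)=M_m$. The cone over $M_m$ is projective \cite{loring}, so there is a $\ast$-homomorphism $\psi:C_0((0,1],M_m)\to A$ with $\pi(\psi(f))|_{H_0}=f(1)$ for all $f$. Choose $f_1,f_2\in C_0((0,1])$ with values in $[0,1]$ such that $f_2f_1=f_1$ and $f_1(1)=1$. With $\epsilon_{jl}$ denoting the matrix units, put
\[
c=\psi(f_1\epsilon_{11}),\qquad e=\psi(f_2\epsilon_{11}),\qquad y=\big(\psi(f_2^{1/2}\epsilon_{j1})\big)_{j=1}^m .
\]
Then $ec=c$, $y^*y=\diag(e,\ldots,e)$ and $\omega(c^*c)=1$. The left ideal generated by all such elements $c$ is therefore not contained in the left kernel of any pure state. So it contains $1$, and finitely many of them generate it.
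\end{proof}

\subsection{$C(X)$-algebras}

Let $X$ be a compact Hausdorff space. A unital $C(X)$-algebra is a unital C*-algebra $A$ together with a unital $\ast$-homomorphism from $C(X)$ to its center. The fiber $A(x)$ is the quotient of $A$ by the closed ideal generated by the functions vanishing at $x$, and $a(x)$ denotes the image of $a\in A$. The function $x\mapsto\|a(x)\|$ is upper semicontinuous, and we do not assume that it is continuous. Every irreducible representation of $A$ factors through a fiber, so a matrix over $A$ is left invertible if and only if it is so in each fiber. Over a zero fiber, all matrices count as left invertible.

\subsection{Notational Conventions}

If $a$ and $b$ are matrices with the same number of columns, then $(a;b)$ is the matrix obtained by placing $a$ above $b$. We write $a\equiv a' \pmod b$ if $a-a'=\beta b$ for some matrix $\beta$. Left invertibility of $(a;b)$ is unaffected if $a$ is changed modulo $b$, or multiplied on the left by an invertible matrix.

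For $\delta>0$, let $\chi_\delta:[0,\infty)\to[0,1]$ be the function that is $0$ on $[0,\delta/2]$, is $1$ on $[\delta,\infty)$, and is affine in between. Note that
\[
\chi_{\delta/2}\chi_\delta=\chi_\delta,\qquad \chi_{2\delta}(1-\chi_\delta)=0,\qquad \chi_\delta(a^*a)\equiv 0\pmod a .
\]

A space is \emph{$(d-1)$-connected} if, for $0\leq j\leq d$, every map into it from $S^{j-1}$ extends to the disc $D^j$. For $j=0$ this says that the space is nonempty. A map from $S^{j-1}$ to a Banach space always has the \emph{radial extension} $\lambda u\mapsto \lambda f(u)$ to $D^j$, which has the same supremum norm.

\section{Main Results}

\begin{defn}
Fix $n\geq 1$. A \emph{problem} over a unital C*-algebra $B$ is a triple $(w,g,b)$, consisting of $w\in M_{n,l}(B)$, a row $g\in M_{1,l}(B)$ and a matrix $b$ with $l$ columns (for some $l$), such that $(w;g;b)$ is left invertible. Its \emph{solution set} is the open set
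\[
R_B(w,g,b):=\{t\in B^n : (w+tg;b)\text{ is left invertible}\}.
\]
\end{defn}

Bass' condition says that every problem with $l=1$ and $b=0$ has a solution. We begin with the passage from the fibers to the whole algebra. The induction is that of \cite{seth}, with a cutoff function taking the place of the fibration used there. The claim in the proof is a selection theorem of a familiar type; compare \cite{uspenskij}.

\begin{prop}\label{prop:gluing}
Let $X$ be a compact metric space with $\dim(X)\leq d$, and let $(w,g,b)$ be a problem over a unital $C(X)$-algebra $A$. If its solution set over each fiber is $(d-1)$-connected, then it has a solution over $A$.
\end{prop}
\begin{proof}
Let $O$ be the set of $(x,t)\in X\times A^n$ such that $t(x)$ is a solution over $A(x)$. It is open, as one sees by lifting a left inverse and using upper semicontinuity. Each slice $O_x\subset A^n$ is $(d-1)$-connected. Indeed, given $f:S^{j-1}\to O_x$ with $j\leq d$, extend its image to a map from $D^j$ to the solution set over $A(x)$. Lift this to a map $F:D^j\to A^n$, and add to $F$ the radial extension of $f-F|_{S^{j-1}}$.

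For $Y\subset X$ and a space $Z$, call a continuous map $f:Y\times Z\to A^n$ \emph{good} if $f(y,z)\in O_y$ for all $y$ and $z$.

\emph{Claim. If $Y\subset X$ is closed and $\dim(Y)+j\leq d$, then every good map $f$ on $Y\times S^{j-1}$ extends to a good map on $Y\times D^j$.}

We induct on $\dim(Y)$, for all $j$ at once, starting from the empty set. Given $y\in Y$, extend $f(y,\cdot)$ to a map $D^j\to O_y$. For $y'$ near $y$, add to this the radial extension of $f(y',\cdot)-f(y,\cdot)$. Since $O$ is open and $D^j$ is compact, we obtain a good extension of $f$ over a neighbourhood of $y$.

Covering dimension and small inductive dimension agree on $Y$ \cite[Theorem 1.7.7]{engelking}. So $Y$ has a relatively open cover $U_1,\ldots,U_r$ such that $\dim(\partial U_i)<\dim(Y)$ and $f$ has a good extension over each $\overline{U_i}$. The closed sets $V_i:=\overline{U_i}\setminus\bigcup_{l<i}U_l$ cover $Y$. Suppose that $F$ is a good extension over $V:=V_1\cup\cdots\cup V_{i-1}$, and let $F'$ be one over $V_i$. The set $W:=V\cap V_i$ lies in $\bigcup_{l<i}\partial U_l$, so $\dim(W)<\dim(Y)$ by the sum theorem \cite[Theorem 1.5.3]{engelking}.

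The maps $F$ and $F'$ together define a good map on $W\times S^j$, which by induction extends to $W\times D^{j+1}$. This gives a good homotopy $H$ on $W\times D^j\times[0,1]$ from $F'$ to $F$, fixed on $W\times S^{j-1}$. By the vector valued Tietze theorem, extend $H$ to a continuous map $V_i\times D^j\times[0,1]\to A^n$ that equals $F'$ at time $0$ and equals $f$ on $V_i\times S^{j-1}$ at all times. The extension is good over a neighbourhood $N$ of $W$ in $V_i$. Choose a continuous $\varphi:V_i\to[0,1]$ that is $1$ on $W$ and $0$ outside $N$. Then $(y,u)\mapsto H(y,u,\varphi(y))$ is a good extension of $f$ over $V_i$ that agrees with $F$ over $W$. So we have a good extension over $V\cup V_i$, and the claim follows after $r$ steps.

Taking $Y=X$ and $j=0$, we get a continuous map $X\to A^n$ whose graph lies in $O$. As the graph is compact, we may approximate, and assume that the map has the form $x\mapsto\sum_i\varphi_i(x)t_i$ with $\varphi_i\in C(X)$ and $t_i\in A^n$. Then $\sum_i\varphi_it_i\in A^n$ is a solution in every fiber, and hence over $A$.
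\end{proof}

We now turn to the connectivity of solution sets. Until \cref{thm:cubes}, we fix positive integers $s,k,J$ and put $n:=s+k$. The following definition keeps track of how many copies of an element $e$ are still unused among the $k$ spare coordinates.

\begin{defn}
A \emph{marked algebra} is a unital C*-algebra $A$ with $\sr(A)\leq s$, together with a positive contraction $e\in A$ for which there is $x\in M_{k,J}(A)$ with $x^*x=\diag(e,\ldots,e)$. Let $B$ be $A$, or $C(Y,A)$ for a compact space $Y$.
\begin{enumerate}
\item A row $g$ over $B$ is \emph{small} if $eg=g$.
\item A matrix $b$ over $B$ has \emph{defect at most $i$} if there are a row $\rho_0$ and small rows $\rho_1,\ldots,\rho_i$ such that $(\rho;b)$ is left invertible, where $\rho=(\rho_0;\ldots;\rho_i)$.
\item An \emph{$i$-problem} is a problem $(w,g,b)$ in which $g$ is small and $b$ has defect at most $i$.
\end{enumerate}
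We write $P(i,d)$ for the statement that the solution set of every $i$-problem over every marked algebra is $(d-1)$-connected.
\end{defn}

Our aim is to prove $P(0,2J)$. The base case is the next lemma.

\begin{lem}\label{lem:base}
$P(i,0)$ holds for $0\leq i\leq J$.
\end{lem}
\begin{proof}
By adding zero rows to $\rho$, we may assume that $i=J$. Put $\rho_+=(\rho_1;\ldots;\rho_J)$ and $\sigma=(\rho_0;x\rho_+)$, so that $\sigma$ has $1+k$ rows. Since $x^*x\rho_+=\rho_+$, the matrix $(\sigma;b)$ is left invertible. Choose $\lambda$ with $\lambda\sigma\equiv1\pmod b$. By \cref{lem:matrices}, there is a left invertible $U\in M_{n,1+k}(A)$ arbitrarily close to $w\lambda$. Then $\Delta:=(U-w\lambda)\sigma$ is close to $0$ and $w+\Delta\equiv U\sigma\pmod b$, so $(w+\Delta;b)$ is left invertible.

Fix $\alpha$ and $\gamma$ with $\alpha w+\gamma g\equiv1\pmod b$. We may assume that $G:=1+\Delta\alpha$ is invertible. Since $w+\Delta\equiv Gw+\Delta\gamma g\pmod b$, the column $G^{-1}\Delta\gamma$ is a solution.
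\end{proof}

\cref{prop:gluing} produces solutions, but we shall need solutions of small norm. We obtain them by applying it to a single $C(\T^p)$-algebra that contains a whole sequence of rescaled problems.

\begin{lem}\label{lem:density}
Assume $P(i,d)$. Let $(A,e)$ be a marked algebra, let $0\leq p\leq d$, and let $B=C(Y,A)$, where $Y$ is $[0,1]^p$ or $S^p$. Then the solution set of every $i$-problem $(w,g,b)$ over $B$ is dense in $B^n$.
\end{lem}
\begin{proof}
The sphere is a union of two closed cubes, and restriction to each of them is an open surjection. Since two dense open sets have dense intersection, we may assume that $Y=[0,1]^p$. As $w$ may be replaced by $w+t_0g$ for any $t_0$, it suffices to find solutions of arbitrarily small norm.

Put $a=(w;b)$, and choose $0<\kappa\leq1/2$ with $a^*a+g^*g\geq\kappa$. For an integer $\nu\geq2$, define
\[
S_\nu=(a^*a+\nu^{-2})^{-1/2},\qquad w_\nu=wS_\nu,\qquad g_\nu=\nu^{-1}gS_\nu,\qquad b_\nu'=bS_\nu .
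\]
These last three matrices are bounded independently of $\nu$. Moreover,
\[
a^*a+\nu^{-2}g^*g\geq(1-\nu^{-2})a^*a+\nu^{-2}\kappa\geq\kappa(a^*a+\nu^{-2}),
\]
so that
\begin{equation}\label{eq:lower1}
w_\nu^*w_\nu+g_\nu^*g_\nu+b_\nu'^*b_\nu'\geq\kappa .
\end{equation}

Next we make the bound on the defect uniform. Let $\rho$ witness the defect of $b$, and choose $\mu=\mu(\nu)>0$ with $(\rho S_\nu)^*(\rho S_\nu)+b_\nu'^*b_\nu'\geq2\mu$. Put $f=1-\chi_\mu(b_\nu'^*b_\nu')$ and $\sigma=\rho S_\nu f$, so that $\sigma^*\sigma\geq\mu f^2$. Define
\[
\rho^{(\nu)}=\sigma(\sigma^*\sigma+\mu)^{-1/2},\qquad b_\nu=(b_\nu';1-f).
\]
The function $\lambda\mapsto\lambda/(\lambda+\mu)$ is operator monotone, so $\rho^{(\nu)*}\rho^{(\nu)}\geq f^2(f^2+1)^{-1}\geq f^2/2$. Hence
\begin{equation}\label{eq:lower2}
\rho^{(\nu)*}\rho^{(\nu)}+b_\nu^*b_\nu\geq \tfrac12f^2+(1-f)^2\geq \tfrac13 .
\end{equation}
Here $\rho^{(\nu)}$ is a contraction whose last $i$ rows are small, $g_\nu$ is small, and $b_\nu\equiv0\pmod{b_\nu'}$.

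Let $\mathcal{A}$ be the C*-algebra of uniformly bounded, uniformly equicontinuous sequences $(a_\nu)_{\nu\geq2}$ of functions $\R^p\to A$. The $\Z^p$-periodic scalar functions make it a unital $C(\T^p)$-algebra. Restriction to a coset $y+\Z^p$ maps $\mathcal{A}$ onto a product of copies of $A$, as one sees using bump functions. By equicontinuity, its kernel is the closed ideal generated by the periodic functions vanishing on that coset. So each fiber has the form $\ell^\infty(I,A)$, and by \cref{lem:product} it is marked by the constant function $e$.

Let $r:\R^p\to[0,1]^p$ be the nearest point retraction. Compose $w_\nu,g_\nu,b_\nu,\rho^{(\nu)}$ with the map $y\mapsto r(y/N_\nu)$, where $N_\nu$ is so large that the resulting functions vary by at most $1/\nu$ on sets of diameter one. These sequences then define matrices over $\mathcal{A}$. By \eqref{eq:lower1} and \eqref{eq:lower2}, they give a problem over $\mathcal{A}$ that is an $i$-problem in each fiber. By $P(i,d)$ and \cref{prop:gluing}, it has a solution.

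Restricting this solution to the cubes $[0,N_\nu]^p$ and rescaling, we obtain a \emph{bounded} sequence $t_\nu\in B^n$ such that $(w_\nu+t_\nu g_\nu;b_\nu')$ is left invertible. Multiplying on the right by $S_\nu^{-1}$ shows that $\nu^{-1}t_\nu\in R_B(w,g,b)$, as required.
\end{proof}

The next lemma is the general position statement that we need. It uses up one copy of $e$.

\begin{lem}\label{lem:position}
Assume $P(i+1,d)$. Let $(A,e)$ be a marked algebra, let $B=C(S^p,A)$ with $p\leq d$, and let $(v,g,b)$ be an $i$-problem over $B$. Given $\tau\in B^n$ and $\delta>0$, there are $\eta\in B^n$ arbitrarily close to $0$, $\tau'\in B^n$ arbitrarily close to $\tau$, and a matrix $\Phi\in M_{l,n}(B)$ such that
\[
\Phi(v+\eta g)\equiv1\pmod b\qquad\text{and}\qquad \Phi\,\tau'\chi_\delta(gg^*)=0 .
\]
\end{lem}
\begin{proof}
We adjoin one column. Put $q=1-\chi_{\delta/2}(gg^*)$, and
\[
\widetilde v=\begin{pmatrix}v&\tau\end{pmatrix},\qquad g_1=\begin{pmatrix}g&0\end{pmatrix},\qquad g_2=\begin{pmatrix}0&gg^*\end{pmatrix},\qquad \widetilde b=\begin{pmatrix}b&0\\0&q\end{pmatrix}.
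\]
The rows $g_1$ and $g_2$ are small, and the column $(gg^*;q)$ is left invertible. It follows that $\widetilde b$ has defect at most $i+1$, and that $(\widetilde v;g_1;g_2;\widetilde b)$ is left invertible.

By \cref{lem:density}, the $(i+1)$-problem $(\widetilde v,g_1,(g_2;\widetilde b))$ has a solution $\eta$ close to $0$. Then $(\widetilde v+\eta g_1,g_2,\widetilde b)$ is an $(i+1)$-problem, and it has a solution $\eta'$ close to $0$. Put $\tau'=\tau+\eta'gg^*$. The first $l$ rows of a left inverse of $(\widetilde v+\eta g_1+\eta'g_2;\widetilde b)$ give $\Phi,\beta,\beta'$ with
\[
\Phi(v+\eta g)+\beta b=1,\qquad \Phi\tau'+\beta'q=0 .
\]
Since $q\chi_\delta(gg^*)=0$, we are done.
\end{proof}

We can now show that one copy of $e$ yields two degrees of connectivity. The second degree comes from the complex coordinate on the circle.

\begin{lem}\label{lem:two_steps}
If $0\leq i<J$, then $P(i+1,d)$ implies $P(i,d+2)$.
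\end{lem}
\begin{proof}
Let $(w,g,b)$ be an $i$-problem over a marked algebra $A$. Its solution set $R$ is nonempty by \cref{lem:base}. We first arrange that there is a matrix $b_0$ of defect at most $i$ with
\begin{equation}\label{eq:b0}
b_0\equiv0\pmod b\qquad\text{and}\qquad b_0g^*=0 .
\end{equation}
Let $\rho$ witness the defect of $b$, choose $\mu>0$ with $\rho^*\rho+b^*b\geq2\mu$, and put $b_0=\chi_\mu(b^*b)$. Since $b^*b\leq\mu+\|b\|^2b_0^2$, the matrix $(\rho;b_0)$ is left invertible. Now replace $g$ by $g(1-\chi_{\mu/2}(b^*b))$. This row is small and congruent to $g$ modulo $b$, so $R$ is unchanged, and \eqref{eq:b0} holds.

Write $E_\delta=\chi_\delta(g^*g)$ and $F_\delta=\chi_\delta(gg^*)$. Then $F_\delta g=gE_\delta\to g$ as $\delta\to0$, and $b_0E_\delta=0$.

Fix $0\leq p\leq d$, and put $B=C(S^p,A)$ and $\mathcal{R}=R_B(w,g,b)=C(S^p,R)$. We show that $\mathcal{R}$ is simply connected. Observe that whether $t$ lies in $\mathcal{R}$ depends only on $tg$. So if $t$ is a point or a loop in $\mathcal{R}$, and $(t'-t)g$ is uniformly close enough to $0$, then the straight line homotopy from $t$ to $t'$ stays in $\mathcal{R}$. We call such a change \emph{harmless}.

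\emph{Step 1: $\mathcal{R}$ is path connected.} Let $t_0,t_1\in\mathcal{R}$. Apply \cref{lem:position} to $(w+t_0g,g,b)$ and $\tau=t_1-t_0$, and consider the path
\[
\lambda\mapsto t_0+\eta+\lambda\tau'F_\delta\qquad(0\leq\lambda\leq1).
\]
Every point $t$ of this path satisfies $\Phi(w+tg)\equiv1\pmod b$, and so lies in $\mathcal{R}$. If $\delta$, $\eta$ and $\tau'-\tau$ are close enough to $0$, then its end-points are harmless changes of $t_0$ and $t_1$.

\emph{Step 2: every loop in $\mathcal{R}$ is freely null-homotopic.} After a harmless change, a loop is a Laurent polynomial
\[
t(z)=\sum_{j=-r}^{q}t_jz^j\qquad(z\in\T,\ t_j\in B^n,\ r,q\geq0).
\]
Suppose that $q\geq1$. We show that $t$ is homotopic to a loop with degrees in $[-r,q-1]$. Repeating this, and then doing the same with $z^{-1}$ in place of $z$, we reach a constant loop.

Choose $\delta$ close to $0$, and define
\[
\begin{array}{lll}
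v=w+t_0g, & b'=b, & \text{if } q=1,\\[3pt]
v=w(1-E_{\delta/4})+t_{q-1}g,\quad & b'=(b(1-E_{\delta/4});b_0),\quad & \text{if } q\geq2 .
\end{array}
\]
In both cases $v\equiv w\pmod g$, the matrices $(g;b')$ and $(g;b)$ are left multiples of one another, and $b'$ has defect at most $i$. So $(v,g,b')$ is an $i$-problem. Apply \cref{lem:position} to it with $\tau=t_q$, to obtain $\eta$, $\tau'$ and $\Phi$. Put
\[
\theta=\tau'F_\delta,\qquad
\sigma=\begin{cases}t_0+\eta&\text{if }q=1,\\ (t_{q-1}+\eta)F_{\delta/2}&\text{if }q\geq2.\end{cases}
\]
If $\delta$, $\eta$ and $\tau'-t_q$ are close enough to $0$, then replacing $t_q$ by $\theta$ and $t_{q-1}$ by $\sigma$ is harmless. Call the new loop $\widetilde t$.

Let $N=\theta g\Phi\in M_n(B)$. Since $\Phi\theta=0$, we have $N\theta=0$ and $N^2=0$. Furthermore,
\begin{equation}\label{eq:N}
N(v+\eta g)\equiv\theta g\pmod{b'}.
\end{equation}
It follows that $Nw\equiv0\pmod{(g;b)}$. In other words, there is $\gamma\in B^n$ with $Nw\equiv\gamma g\pmod b$. If $q=1$, then \eqref{eq:N} shows that we may take $\gamma=\theta-N\sigma$, and we do so. For $0\leq\lambda\leq1$, define
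\[
t^\lambda(z)=\widetilde t(z)-\lambda z\,\big(N\widetilde t(z)+\gamma\big).
\]
Then
\[
w+t^\lambda(z)g\equiv(1-\lambda zN)\big(w+\widetilde t(z)g\big)\pmod b,
\]
and $1-\lambda zN$ is invertible because $N^2=0$. So $t^\lambda$ is a homotopy in $\mathcal{R}$.

The loop $t^1$ has no terms of degree less than $-r$, and its coefficient of $z^{q+1}$ is $-N\theta=0$. If $q=1$, its coefficient of $z^q$ is $\theta-N\sigma-\gamma=0$. If $q\geq2$, that coefficient is $\theta-N\sigma$. In this case $(1-E_{\delta/4})E_{\delta/2}=0$, so that $\sigma g=(v+\eta g)E_{\delta/2}$ and $b'E_{\delta/2}=0$. By \eqref{eq:N},
\[
N\sigma g=\theta gE_{\delta/2}=\tau'F_\delta F_{\delta/2}\,g=\theta g .
\]
So $(\theta-N\sigma)g=0$, and deleting this term is harmless. This completes Step 2.

By Step 1, every map $S^p\to R$ with $p\leq d$ is homotopic to a constant. The evaluation fibration $C(S^d,R)\to R$ has a section, so $\pi_{d+1}(R)$ embeds in $\pi_1(C(S^d,R))$, which vanishes by Step 2. Thus $R$ is $(d+1)$-connected.
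\end{proof}

\begin{theorem}\label{thm:cubes}
Let $A$ be a unital C*-algebra with $\sr(A)\leq s$ that has no nonzero representation of dimension less than $m$. Let $k\geq0$ and $n=s+k$.
\begin{enumerate}
\item $\sr(C([0,1]^p,A))\leq n$ for all $p\leq2mk$.
\item For every $(w;h)\in\Lg_{n+1}(A)$, the set $\{t\in A^n:w+th\in\Lg_n(A)\}$ is $(2mk-1)$-connected. In particular, so is $\Lg_n(A)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We may assume that $k\geq1$. Put $J=mk$. By \cref{lem:base} and $J$ applications of \cref{lem:two_steps}, $P(0,2J)$ holds. Take $c_i,e_i,y_i$ as in \cref{lem:pieces}. The matrix $\diag(y_i,\ldots,y_i)\in M_{k,J}(A)$ shows that $(A,e_i)$ is a marked algebra, and $c_i$ is small for this marking.

Let $B=C([0,1]^p,A)$ and $w\in B^n$. The column $(w;c_1;\ldots;c_r)$ is left invertible. Suppose that $w'\in B^n$ is such that $(w';c_1;\ldots;c_i)$ is left invertible. Every matrix with a single column has defect $0$, as one sees by taking $\rho_0=1$. So $(w',c_i,(c_1;\ldots;c_{i-1}))$ is a $0$-problem for the marking $e_i$, where the last entry is read as $0$ if $i=1$. By \cref{lem:density}, there is $w''$ arbitrarily close to $w'$ such that $(w'';c_1;\ldots;c_{i-1})$ is left invertible. After $r$ steps, we have approximated $w$ by an element of $\Lg_n(B)$.

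(2) Let $0\leq j\leq2mk$, and consider a map from $S^{j-1}$ to the given set. Extend it to a continuous map $t:D^j\to A^n$, and put $\varphi(u)=1-|u|$ for $u\in D^j$. The column $(w+th;\varphi h)$ is left invertible at each point of $D^j$, and hence over $C(D^j,A)$. By part (1) and \cref{thm:facts}(1), there is $t'\in C(D^j,A)^n$ such that $w+(t+\varphi t')h$ is left invertible. Then $t+\varphi t'$ is the required extension. The last statement is the case $w=0$, $h=1$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Put $k=\lceil d/2m\rceil$ and $n=s+k$, and let $(w;h)\in\Lg_{n+1}(A)$. By \cref{thm:cubes}(2), the solution set of the problem $(w,h,0)$ over each fiber is $(d-1)$-connected. By \cref{prop:gluing}, there is $t\in A^n$ with $w+th\in\Lg_n(A)$. Hence $\sr(A)\leq n$ by \cref{thm:facts}(1).
\end{proof}

\begin{rem}\label{rem:sharp}
Given $s,m,d$, put $p=2m(s-1)+1$ and $D=M_m(C([0,1]^p))$. Every irreducible representation of $D$ has dimension $m$. By \cref{thm:facts}(3), $\sr(D)=s$ and
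\[
\sr(C([0,1]^d)\otimes D)=\left\lceil\frac{m(s-1)+\lceil d/2\rceil}{m}\right\rceil+1=s+\left\lceil\frac{d}{2m}\right\rceil .
\]
So the bound in \cref{thm:main} is attained, even by trivial fields.
\end{rem}

\begin{proof}[Proof of \cref{thm:consequences}]
(1) For unital $A$, this is \cref{thm:main} with $d=2$ and $m=1$. Otherwise, $C([0,1]^2)\otimes A$ is an ideal in $C([0,1]^2)\otimes A^+$, and we apply \cref{thm:facts}(2).

(2) By \cref{thm:cubes}(2), $\Lg_{n+1}(A)$ is $(2m(n-s+1)-1)$-connected. The map $GL_{n+1}(A)\to\Lg_{n+1}(A)$ that takes a matrix to its last column is a Serre fibration, and its fiber over the last basis vector deformation retracts onto $GL_n(A)$ \cite{corach, rieffel2}. Since $GL_n(A)$ deformation retracts onto $U(M_n(A))$, compatibly with the inclusions, the long exact sequence of homotopy groups gives the result.

(3) Here $m$ may be taken arbitrarily large. So $\sr(C([0,1]^p,A))\leq s+1$ for all $p$ by \cref{thm:cubes}(1). For any compact Hausdorff space $X$, the algebra $C(X)\otimes A$ is an inductive limit of quotients of these algebras, and \cref{thm:facts}(2) applies. By part (2), the inclusion $U(M_n(A))\to U(M_{n+1}(A))$ is a weak homotopy equivalence for every $n\geq s$. In particular, so is $U(M_r(M_s(A)))\to U(M_{r+1}(M_s(A)))$ for every $r\geq1$. This says that $M_s(A)$ is $K$-stable in the sense of \cite{thomsen}.
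\end{proof}

\end{document}
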